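\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\KK}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\sC}{\mathscr C}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fN}{\mathfrak N}
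\newcommand{\ttT}{\mathtt T}
\newcommand{\one}{\mathbf 1}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\unr}{unr}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Rigid cohomology of the ordinary locus]{Rigid cohomology of the ordinary locus and singularities of Hilbert eigenvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a totally real field and an unramified prime $p$, we compute in every degree the cuspidal part of the rigid cohomology of the ordinary locus of the Hilbert modular variety. Equivalently, we compute in all slopes the cuspidal cohomology of the complex of theta operators on overconvergent Hilbert cusp forms. The contribution of an automorphic representation lies in the middle degree exactly when none of its crystalline Frobenii above $p$ is a scalar. This answers a question of Tian and Xiao. The main step is an $R=\TT$ theorem for the Hilbert eigenvariety at classical points of Iwahori level and at their companions, with no hypothesis on slopes, Satake parameters or residual representations. It also shows that the eigenvariety is not Gorenstein at a classical point with a scalar Frobenius.
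\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Coleman \cite{Col} identified the cokernel of $\theta^{k-1}$ on overconvergent elliptic cusp forms with a rigid cohomology group of the ordinary locus, and he computed that group. His computation is valid in all slopes, and the small slope classicality criterion is one of its consequences. For Hilbert modular forms, the operator $\theta^{k-1}$ is replaced by a complex. Tian and Xiao \cite{TX} proved that this complex computes the rigid cohomology of the ordinary locus, and they determined its Euler characteristic; see also Johansson \cite{Joh}. This suffices in small slope, where the complex has a single term. They asked whether the cohomology is concentrated in the middle degree, and indicated that the answer depends on the Satake parameters at $p$. Their later work \cite{TX2} shows, for $p$ inert, that the Gysin maps from the Goren--Oort cycles are injective when the two parameters are distinct. It also notes that injectivity fails for a surface in weight two when they are equal.

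In this paper we determine the individual cohomology groups. Let $F$ be a totally real field of degree $g\geq2$, and let $p$ be a prime unramified in $F$. For $\fp\mid p$ put $d_\fp=[F_\fp:\Q_p]$. Fix a cohomological multiweight $(k,w)$. For a set $I$ of embeddings of $F$, let $k^I$ be obtained from $k$ by changing $k_\tau$ to $2-k_\tau$ for $\tau\in I$. The complex in question is
\[
\sC_k^\bullet\colon\quad \cdots\longrightarrow\bigoplus_{\#I=2}S^\dagger_{k^I}\longrightarrow\bigoplus_{\#I=1}S^\dagger_{k^I}\xrightarrow{\ \sum\Theta_\tau\ }S^\dagger_k ,
\]
placed in degrees $[0,g]$, where $S^\dagger_m$ denotes the overconvergent cusp forms of multiweight $(m,w)$. Its cohomology is the group $H^\star_\rig(X^{\mathrm{tor},\mathrm{ord}},\mathsf D;\mathscr F^{(k,w)})$ of \cite{TX}, which we abbreviate to $H^\star_\rig$. In the limit over all tame levels, this is an admissible representation of $\GL_2(\mathbb A_F^{\infty,p})$.

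Let $\pi$ be a cuspidal automorphic representation of multiweight $(k,w)$ with an Iwahori fixed vector at $p$; no other cuspidal representation contributes. Let $\mu_i(\pi)$ be the multiplicity of $\pi^{\infty,p}$ as a subquotient of $H^i_\rig$, and let $\rho$ be the $p$-adic Galois representation of $\pi$. We call $\fp$ \emph{scalar} if $\pi_\fp$ is unramified and the linear operator $\varphi^{d_\fp}$ on $D_\cris(\rho|_{\Gal_{F_\fp}})$ is a scalar.

\begin{thm}[Theorem~\ref{T:cohomology}]\label{T:A}
We have $\sum_i\mu_i(\pi)t^i=\prod_{\fp\mid p}P_\fp(t)$, where
\[
P_\fp(t)=
\begin{cases}
t^{d_\fp}&\text{if $\pi_\fp$ is a twist of the Steinberg representation},\\
2\,t^{d_\fp}&\text{if $\pi_\fp$ is unramified and $\fp$ is not scalar},\\
(d_\fp+1)\,t^{d_\fp}+(d_\fp-1)\,t^{d_\fp-1}&\text{if $\fp$ is scalar}.
\end{cases}
\]
A scalar prime has $d_\fp\geq2$. Hence the $\pi$-part of $H^\star_\rig$ is concentrated in degree $g$ if and only if no prime above $p$ is scalar.
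\end{thm}

Scalar primes do occur. For example, take an elliptic curve over $\Q$ with $a_p=0$, and base change it to a real quadratic field in which $p$ is inert. Thus Coleman's equality between the cokernel of the theta operators and the classical forms can fail for Hilbert modular forms, and Theorem~\ref{T:A} says by how much. The proof also keeps track of the operators $U_\fp$. It gives the cuspidal part of \cite[Theorem~7.1]{TX} without the conjecture on partial Frobenii assumed there, and with $U_\fp$ in place of $U_\fp^2$ (Corollary~\ref{C:euler}).

The last two cases of Theorem~\ref{T:A} come from one formula. Up to a shift, $P_\fp$ describes the cohomology of $\cO(d_\fp)$ on the derived fixed locus of $\varphi^{d_\fp}$ in $\PP^1$. An answer of this shape is suggested, for $\ell$-adic cohomology, by the coherent Springer theory of \cite{BCHN,Hel,Zhu}. We do not use that theory.

We deduce Theorem~\ref{T:A} from a description of the eigenvariety. A \emph{refinement} of $\pi$ is a choice $\alpha=(\alpha_\fp)$ of an eigenvalue of $U_\fp$ on $\pi_\fp^{\Iw_\fp}$ for each $\fp$. It defines a point on the eigenvariety $\cE$ of Andreatta--Iovita--Pilloni \cite{AIP}. Here we fix $w$, and take the tame level to be the prime-to-$p$ conductor of $\pi$. Theorem~\ref{T:RT} describes the completed local ring at this point by Galois-theoretic equations, and has the following consequence.

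\begin{thm}[Theorem~\ref{T:gorenstein}]\label{T:B}
If no prime above $p$ is scalar, then $\cE$ is a local complete intersection at $(\pi,\alpha)$. If some prime is scalar, then $\cE$ is not Gorenstein, and in particular is singular, at $(\pi,\alpha)$.
\end{thm}

Say that $\alpha$ is \emph{$I$-critical} if the following holds for each $\fp$: there is a $\varphi$-stable rank one submodule of $D_\cris(\rho|_{\Gal_{F_\fp}})$, with $\varphi^{d_\fp}=\alpha_\fp$, whose $\tau$-component is the Hodge line for all $\tau\in I$ above $\fp$.

\begin{thm}[Theorem~\ref{T:companion}]\label{T:C}
The eigenform attached to $(\pi,\alpha)$ lies in the image of $\prod_{\tau\in I}\Theta_\tau\colon S^\dagger_{k^I}\to S^\dagger_k$ if and only if $\alpha$ is $I$-critical.
\end{thm}

For $F=\Q$, the analogue of Theorem~\ref{T:C} is due to Breuil--Emerton \cite{BE}. Eigenvarieties have been studied at critical points by Kisin \cite{Kis}, Bella\"iche \cite{Bel} and Breuil--Hellmann--Schraen \cite{BHS}, and in the Hilbert case by Bergdall--Hansen \cite{BH} and Hsu \cite{Hsu}. The smoothness theorem of \cite{BH} and the local model of \cite{BHS} require distinct Frobenius eigenvalues. The singularities found in \cite{BHS,HHS} occur for $\GL_n$ with $n\geq3$. Jiang's recent classicality theorem \cite{Jia} allows any $p$, but it is a statement about which eigensystems are classical, not about multiplicities.

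We now explain the proof when $F$ is real quadratic and $p$ is inert and scalar. By the $q$-expansion principle, each term of $\sC_k^\bullet$ localized at $(\pi,\alpha)$ is dual to a fibre of $\cE$ over the weight space. Following \cite{BHS}, we attach to a deformation of $\rho$ the two operators
\[
\nu_\tau=\begin{pmatrix}\kappa_\tau&x_\tau\\0&-\kappa_\tau\end{pmatrix}
\]
of Fontaine. By a theorem of Newton--Thorne \cite{NT}, their four entries generate the global deformation ring. Since Frobenius is scalar, the eigenvalue $\alpha$ does not determine a triangulation: there is a $\PP^1$ of choices. A triangulation of the deformation is a point $v\in\PP^1$ satisfying three equations
\[
2\kappa_1u_1(v)+x_1y_1(v)=2\kappa_2u_2(v)+x_2y_2(v)=0,\qquad v\wedge\gamma v=0 .
\]
Here $u_\tau,y_\tau$ are linear forms, and the matrix $\gamma$ measures the variation of Frobenius.

The difficulty is that we know nothing about the derivatives of $\gamma$. So the usual tangent space argument gives neither the dimension nor the irreducibility of the space defined by these equations. The first step replaces that argument by an isomorphism criterion (Proposition~\ref{P:criterion}). Its only inputs are that $\cE$ is Cohen--Macaulay and that $\pi$ has two oldforms at $p$.

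The second step treats the weights $k^I$, by induction on $I$. As in \cite{Ber,BHS}, we move the weight. We make all but one of its entries large, so that the complex has two terms and the Euler characteristic formula of \cite{TX} determines its cohomology.

Finally, in fixed weight the equation at $\tau$ becomes $x_\tau y_\tau=0$, and $\Theta_\tau$ is dual to restriction to $y_\tau=0$. It follows that the localized complex is dual to a Koszul complex on the $x_\tau$. The unknown derivatives of $\gamma$ then drop out.

We leave three questions open. We do not treat ramified $p$, nor the $\ell$-adic analogue of Theorem~\ref{T:A}. We also do not prove that $\varphi^{d_\fp}$ is semisimple; if it is, as conjectured, then ``scalar'' just means that the two Satake parameters are equal.

\subsection*{Structure of the paper}
Section~\ref{S:prelim} collects the facts we need on overconvergent forms and their families. Section~\ref{S:koszul} is commutative algebra and can be read independently. Section~\ref{S:galois} derives the equations satisfied by the eigenvariety, and Section~\ref{S:RT} proves that there are no others. The rigid cohomology is computed in Section~\ref{S:cohomology}.

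\subsection*{Notation}
We use the normalizations of \cite{TX}. We fix an isomorphism $\mathbb C\simeq\overline\Q_p$ and a sufficiently large finite extension $L$ of $\Q_p$. Put $\Sigma=\Hom(F,L)=\coprod_\fp\Sigma_\fp$, and write $\fp(\tau)$ for the prime induced by $\tau$. The letter $\fp$ always denotes a prime above $p$, and $\val_p(p)=1$.

The representation $\pi$ is fixed, and $\fN$ is its prime-to-$p$ conductor. Unless stated otherwise, the tame level is $K_1(\fN)$. The representation $\rho$ is absolutely irreducible and satisfies local-global compatibility at all finite places; for the places above $p$ see \cite{Sai,Ski}. In particular it is semistable above $p$, and the refinements at $\fp$ are the eigenvalues of $\varphi^{d_\fp}$ on $D_\cris$. The Hodge filtration at $\tau$ has jumps $\frac{w-k_\tau}2$ and $\frac{w+k_\tau-2}2$, and the \emph{Hodge line} is its nontrivial step.

We write $\cR$ for the Robba ring of $F_\fp$, with coefficients clear from the context, and $\cR(\delta)$ for the rank one $(\varphi,\Gamma)$-module of a character $\delta$ of $F_\fp^\times$. The unramified character sending $p$ to $c$ is $\unr(c)$. The weight of $\delta$ at $\tau$ is $\wt_\tau(\delta)$, normalized by $\wt_\tau(\tau)=1$. Koszul complexes $\Kos(-)$ lie in degrees $\leq0$.

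\section{Preliminaries on Overconvergent Hilbert Modular Forms}\label{S:prelim}

We recall the results of \cite{TX} and \cite{AIP} in the form needed later. We then bound the cokernel of a single theta operator when the other weights are large.

\subsection{The theta complex}\label{SS:theta}
An \emph{integral weight} is an $m\in\Z^\Sigma$ with all $m_\tau\equiv w\pmod 2$. Let $\mathscr H$ be the algebra generated by $T_v,S_v$ for $v\nmid p\fN$ and by $U_v$ for $v\mid p\fN$. On $S^\dagger_m$ put
\[
U^0_\fp=p^{-\sum_{\tau\in\Sigma_\fp}(w-m_\tau)/2}\,U_\fp .
\]
The \emph{slope} of an eigensystem is the valuation of $\prod_\fp U^0_\fp$. If all $m_\tau\geq2$, we have the complex $\sC^\bullet_m$. The additional condition $w\geq m_\tau$ of \cite{TX} can be removed by twisting by a power of the norm. We use the following facts.

\begin{enumerate}
\item[(a)] The operators $\Theta_\tau$ are Hecke equivariant and commute with each other. The complex $\sC_m^\bullet$ computes the rigid cohomology of the ordinary locus, which is finite dimensional. On it one has $U_\fp\,\mathrm{Fr}_\fp=p^{d_\fp}S_\fp$, where $\mathrm{Fr}_\fp$ is the partial Frobenius; so $U_\fp$ is invertible there \cite[Theorem~3.5, Lemma~3.20, Proposition~4.10]{TX}.
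\item[(b)] The eigenvalues of $U^0_\fp$ on $S^\dagger_{m^I}$ have valuation $\geq0$ \cite[Corollary~3.24]{TX}.
\item[(c)] Given $h$, the slope $\leq h$ subspace of $S^\dagger_m$ consists of classical cusp forms once all $m_\tau$ are large \cite[Proposition~6.3 and its proof]{TX}.
\item[(d)] By the $q$-expansion principle, the eigenspaces of $\mathscr H$ in $S^\dagger_m$ have dimension at most one. So the dual of a finite slope generalized eigenspace is a cyclic $\mathscr H$-module. Moreover $\Theta_\tau$ is injective, since it multiplies each Fourier coefficient of a cusp form by a nonzero number \cite[Remark~2.17]{TX}.
\end{enumerate}

\subsection{Families}\label{SS:families}
We view an integral weight $m$ as the character $\prod_\tau\tau^{(m_\tau-w)/2}$ of $(\cO_F\otimes\Z_p)^\times$. In the rigid space of all characters, $m$ has a basis of neighbourhoods $W$ which are polydiscs in the coordinates $\wt_\tau$. For each $h$ and each small enough $W$, there is a finite projective $\cO(W)$-module with a Hecke action, whose fibre at any integral weight $m'\in W$ is the slope $\leq h$ subspace of $S^\dagger_{m'}$. This follows from \cite[Theorem~4.4 and \S5]{AIP}; see also \cite[\S5]{Hsu}. The operators which interpolate at $p$ are the $U^0_\fp$.

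The Hecke algebras of these modules glue to the eigenvariety $\cE$. Let $\delta_\fp\colon F_\fp^\times\to\cO(\cE)^\times$ be the character given by the weight on the units and sending $p$ to $U^0_\fp$. Over an integral weight $m$ we have
\begin{equation}\label{E:delta}
\delta_\fp=\unr(U_\fp)\prod_{\tau\in\Sigma_\fp}\tau^{(m_\tau-w)/2}.
\end{equation}

\begin{prop}\label{P:family}
Let $\xi\in\cE(L)$ be a point of integral weight $m$ at which $T_v$ and $S_v$ have the same eigenvalues as on $\pi$. Then $\xi$ has a connected affinoid neighbourhood $U$, finite over a polydisc $W$, such that $\xi$ is the only point of $U$ above $m$, each $\val_p(U^0_\fp)$ is constant on $U$, and the following hold.
\begin{enumerate}
\item $U$ is reduced and flat over $W$. The dual of the module of forms on $U$ is free of rank one over $\cO(U)$.
\item There is a representation $\rho_U\colon\Gal_F\to\GL_2(\cO(U))$ deforming $\rho$, unramified outside $p\fN$, with Frobenius traces $T_v$ and constant determinant. Its Sen weights at $\tau\in\Sigma_\fp$ are $\wt_\tau(\delta_\fp)$ and $1-w-\wt_\tau(\delta_\fp)$. Its conductor at every point is divisible by $\fN$.
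\item For $v\mid\fN$, the value $\xi(U_v)$ is the eigenvalue on the new vector of $\pi_v$. The ring $\widehat\cO_{U,\xi}$ is topologically generated by the $T_v$ and the $U^0_\fp$.
\item There is a proper surjection $U'\to U$, with $U'$ reduced and all its components dominating $W$, such that locally on $U'$ there are maps $\cR(\delta_\fp)\to D_\rig(\rho_U|_{\Gal_{F_\fp}})$ which are nonzero at every point.
\end{enumerate}
In particular, at a point of $U$ of integral weight, $U_\fp$ is an eigenvalue of $\varphi^{d_\fp}$ on $D_\cris$.
\end{prop}

\begin{proof}
Take for $U$ the connected component of $\xi$ over a small $W$; we shrink $W$ freely. By \ref{SS:theta}(d) and Nakayama's lemma, the dual of the module of forms is cyclic over $\cO(U)$. It is faithful, hence free of rank one, and so $U$ is flat over $W$.

Call a point \emph{very regular} if its weight is integral with all entries large. Such points are Zariski dense in $U$, and they are classical by \ref{SS:theta}(c). As the slope is bounded, they are unramified at $p$, and the two Frobenius eigenvalues at each $\fp$ have different valuations. Their Galois representations interpolate to a pseudocharacter on $U_{\mathrm{red}}$. Since $\rho$ is absolutely irreducible, after shrinking $W$ this is the trace of a representation $\rho_U$. The assertions on its determinant and Sen weights follow by density.

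Let $v\mid\fN$, and consider the Weil--Deligne representation of $\rho_U$ at $v$. The action of inertia through a finite quotient is constant. Near $\xi$, the rank of the monodromy operator is at least its rank at $\xi$. So the conductor is everywhere divisible by $\fN$. It follows that the very regular points are new at $\fN$. Hence $\mathscr H$ acts semisimply on the fibres above their weights, and these fibres are reduced. By flatness $U$ is reduced. This proves (1) and (2).

The rank of the monodromy operator at the very regular points must equal its rank at $\xi$, so it is constant. The inertia invariants of $\rho_U$ at $v$ therefore form a direct summand of rank at most one, whose formation commutes with base change. By density, $U_v$ is the trace of Frobenius on this summand. Over a quotient of $\widehat\cO_{U,\xi}$ in which the $T_v$ are constant, $\rho_U$ is constant, and hence so are $S_v$, the weight, and $U_v$ for $v\mid\fN$. This proves (3).

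At a very regular point, the space of maps $\cR(\delta_\fp)\to D_\rig$ is one-dimensional, and by weak admissibility the image of a nonzero map is saturated. So (4) follows from \cite[Theorem~6.3.9]{KPX}, applied to the dual family on each irreducible component, for one $\fp$ after another. The last assertion follows from (4) and \eqref{E:delta}.
\end{proof}

The next lemma is where the Goren--Oort stratification enters.

\begin{lemma}\label{L:coleman}
Keep the notation of Proposition~\ref{P:family}. Let $\tau\in\Sigma_\fp$ satisfy $m_\tau\geq2$. If $d_\fp=1$, assume that $\val_p(U^0_\fp)\geq m_\tau-1$ on $U$. Then there is a constant $c$ with the following property. Let $m'\in W$ be an integral weight with $m'_\tau=m_\tau$ and $m'_\sigma\geq c$ for $\sigma\neq\tau$, and let $\xi'\in U(\overline\Q_p)$ lie above $m'$. Then the generalized $\xi'$-eigenspace of
\[
\operatorname{coker}\big(\Theta_\tau\colon S^\dagger_{m'^{\{\tau\}}}\longrightarrow S^\dagger_{m'}\big)
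\]
has dimension at most one, and it vanishes unless $\rho_{\xi'}$ is de Rham.
\end{lemma}

\begin{proof}
Let $h$ be the slope on $U$. Consider the summand of $\sC^\bullet_{m'}$ on which $\prod_{\fp'}U_{\fp'}$ has the same valuation as at $\xi'$. By \ref{SS:theta}(b), if $c-1>h$, only the terms $I=\{\tau\}$ and $I=\emptyset$ survive. As $\Theta_\tau$ is injective, the cohomology of this summand is the corresponding part of the cokernel, in degree $g$. It is therefore determined by the Euler characteristic.

That Euler characteristic is computed by \cite[Propositions~4.10, 4.13 and 5.24]{TX}, as a module for the tame Hecke algebra and the operator $\Phi=\prod_{\fp'}(\mathrm{Fr}_{\fp'}^2S_{\fp'}^{-1})^N$, with $N=g!$. This part of \cite{TX} is unconditional. Only cuspidal representations of multiweight $(m',w)$ with Iwahori fixed vectors occur. So if our eigenspace is nonzero, the tame eigensystem of $\xi'$ comes from such a representation $\pi'$, and $\rho_{\xi'}$ is de Rham.

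Let $\alpha'_{\fp'}=\xi'(U_{\fp'})$ and $\beta'_{\fp'}$ be the eigenvalues of $\varphi^{d_{\fp'}}$ on $D_{\mathrm{st}}$. Put $e_{\fp'}=\val_p(\beta'_{\fp'}/\alpha'_{\fp'})/d_{\fp'}$, so that
\[
d_{\fp'}e_{\fp'}=\sum_{\sigma\in\Sigma_{\fp'}}(m'_\sigma-1)-2\val_p(U^0_{\fp'}).
\]
If $\Sigma_{\fp'}\neq\{\tau\}$, then $e_{\fp'}$ tends to infinity with $c$. If $\Sigma_{\fp'}=\{\tau\}$, then $-2h\leq e_{\fp'}<0$. A Steinberg component has $e_{\fp'}=1$, so $\pi'$ is unramified at $p$.

By the cited results, the $\pi'$-part of the Euler characteristic is a signed sum of copies of $(\pi'^{\infty,p})^{K_1(\fN)}$. The copies coming from the stratum indexed by $\ttT\subseteq\Sigma$ have eigenvalues of $\Phi$ of valuation
\[
N\Big(g+\#\ttT-\#I_\ttT+2j+\sum_{\sigma\notin\ttT\cup I_\ttT}\epsilon_\sigma e_{\fp(\sigma)}\Big),\qquad 0\leq j\leq\#I_\ttT,\quad\epsilon_\sigma=\pm1 .
\]
Here $I_\ttT\subseteq\Sigma-\ttT$ indexes the $\PP^1$-factors of the stratum, and $\#I_\ttT\leq\#\ttT$. For $\ttT=\emptyset$ each choice of signs occurs once.

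By \ref{SS:theta}(a), $\Phi$ has valuation $N(g+\sum_{\sigma}e_{\fp(\sigma)})$ on our summand. Equating the two valuations gives
\[
\sum_{\sigma\in\Sigma} n_\sigma e_{\fp(\sigma)}=\#\ttT-\#I_\ttT+2j\in[0,g],
\]
where $n_\sigma=1$ for $\sigma\in\ttT\cup I_\ttT$ and $n_\sigma=1-\epsilon_\sigma$ otherwise. For $c$ large, the upper bound forces $n_\sigma=0$ whenever $\Sigma_{\fp(\sigma)}\neq\{\tau\}$. The lower bound then forces $n_\tau=0$ in the remaining case. So $\ttT=\emptyset$ and all signs are $+1$. Thus one copy of $(\pi'^{\infty,p})^{K_1(\fN)}$ contributes. It has dimension at most one, because $\fN$ divides the conductor of $\pi'$.
\end{proof}

\section{Formalism of Koszul Complexes on Products of Projective Lines}\label{S:koszul}

In this section we study the equations described in the introduction, allowing their coefficients to be arbitrary. Pushing forward a Koszul complex is the Kempf--Weyman technique \cite{Wey}.

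\subsection{Setup}\label{SS:datum}
Put $A=L[[\kappa_\tau,x_\tau:\tau\in\Sigma]]$, with maximal ideal $\fm$, and put $\Lambda=L[[\kappa_\tau:\tau\in\Sigma]]$. Suppose that we are given, for each $\fp$,
\begin{itemize}
\item a free $A$-module $V_\fp$ of rank $1$ or $2$;
\item an endomorphism $\gamma_\fp$ of $V_\fp$ which is nilpotent modulo $\fm$;
\item for each $\tau\in\Sigma_\fp$, two linear forms $u_\tau,y_\tau$ which generate $V_\fp^\vee$.
\end{itemize}
If $V_\fp$ has rank $2$ and $d_\fp=1$, we assume that $\gamma_\fp\not\equiv0\pmod\fm$. Let $r$ be the number of $\fp$ for which $V_\fp$ has rank $2$.

Let $P\simeq(\PP^1_A)^r$ be the product of the spaces of lines in the $V_\fp$, with tautological bundles $\cO_\fp(-1)$. Then $u_\tau$ and $y_\tau$ are sections of $\cO_{\fp(\tau)}(1)$. When $V_\fp$ has rank $2$, we trivialize $\wedge^2V_\fp$ and view $Q_\fp(v)=v\wedge\gamma_\fp v$ as a section of $\cO_\fp(2)$. We write $Q$ for the collection of these $r$ sections. For $I\subseteq\Sigma$ put
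\[
s^I_\tau=\begin{cases}2\kappa_\tau u_\tau+x_\tau y_\tau&\text{if }\tau\notin I,\\ y_\tau&\text{if }\tau\in I.\end{cases}
\]
Let $Z_I\subseteq P$ be the common zero scheme of $s^I$ and $Q$. We define
\[
\cK_I=\Kos(s^I)\otimes\Kos(Q),\qquad R_I^\bullet=R\Gamma(P,\cK_I),\qquad R_I=H^0(R_I^\bullet).
\]
Finally put $B=A[a_\fp:\fp\mid p]/(\det(a_\fp-\gamma_\fp))_\fp$. This is a local ring, free of rank $2^r$ over $A$. Sending $a_\fp$ to the eigenvalue of $\gamma_\fp$ on $\cO_\fp(-1)$ defines a ring map $B\to\Gamma(Z_I,\cO)$.

\begin{lemma}\label{L:basic}
\begin{enumerate}
\item $R_I^\bullet$ is a perfect complex of $A$-modules with Tor-amplitude in $[-g,0]$.
\item There is an isomorphism $B\simeq R\Gamma(P,\Kos(Q))$. The induced map $B\to R_I$ is surjective, and its composite with $R_I\to\Gamma(Z_I,\cO)$ is the ring map above.
\item The supports of $R_I^\bullet$ and of $R_I$ both equal the image of $Z_I$ in $\Spec A$. If this image has dimension at most $g$, then $R_I^\bullet\simeq R_I$, and $R_I$ is zero or Cohen--Macaulay of dimension $g$.
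\end{enumerate}
\end{lemma}

\begin{proof}
By the K\"unneth formula, it suffices to prove (1) and (2) for the factor at a single $\fp$, with $g$ replaced by $d=d_\fp$. In rank one they are clear, so assume that the rank is two. For $1\leq j\leq d+1$, the term of the Koszul complex in degree $-j$ is a sum of line bundles of negative degree. Its cohomology is a free module in total degree $1-j$. This gives (1).

The complex $R\Gamma(\Kos(Q_\fp))$ is an extension of $H^1(\cO(-2))$ by $H^0(\cO)$, in degree zero. In coordinates $(v_1,v_2)$, the functions $(\gamma_\fp v)_i/v_i$ on the two standard charts differ by $\pm Q_\fp/v_1v_2$. They therefore define a class $a_\fp$ which maps to a generator of $H^1(\cO(-2))$ and restricts to the eigenvalue on $Z_I$. So $1,a_\fp$ is a basis. The quotient $\cK_I/\Kos(Q_\fp)$ is filtered by copies of $\cO(-j)[j]$ and $\cO(-j-2)[j+1]$ with $j\geq1$. Since $H^1(\cO(-1))=0$, all of these have cohomology in negative degrees only. This gives (2).

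The complex $\cK_I$ is acyclic outside $Z_I$. By (2), an element of $A$ which kills $R_I$ vanishes on $Z_I$. So the three sets in (3) agree. The last assertion follows from (1), the acyclicity lemma and the Auslander--Buchsbaum formula, as $A$ is regular of dimension $2g$.
\end{proof}

\begin{prop}[Isomorphism criterion]\label{P:criterion}
Let $T$ be a quotient of $R_\emptyset$ which is a Cohen--Macaulay $A$-module of dimension $g$, and assume that $\dim_LT/\fm T\geq2^r$. Then $R^\bullet_\emptyset\to T$ is a quasi-isomorphism. Moreover
\begin{equation}\label{E:type}
\dim_L\Ext^g_A(T,A)\otimes_AL=\prod_\fp n_\fp,
\end{equation}
where $n_\fp=1$ if $V_\fp$ has rank one, $n_\fp=d_\fp+1$ if it has rank two and $\gamma_\fp\equiv0\pmod\fm$, and $n_\fp=2$ otherwise.
\end{prop}

\begin{proof}
We omit the index $\emptyset$. Put $\mathcal V=\bigoplus_\tau\cO_{\fp(\tau)}(-1)$ and $\cL=\det\mathcal V^\vee=\bigotimes_\fp\cO_\fp(d_\fp)$. The lowest term of $\Kos(Q)$ is the dualizing sheaf $\omega$ of $P/A$, so the lowest term of $\cK$ is $\cL^{-1}\otimes\omega$. By Serre duality and the self-duality of Koszul complexes,
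\[
R\Hom_A(R^\bullet,A)\simeq R\Gamma(P,\cK\otimes\cL)[-g].
\]
Put $E=\Ext^g_A(R^\bullet,A)=H^0(P,\cK\otimes\cL)$. The natural map $\Gamma(P,\cL)\to E$ is surjective. Indeed, on a factor $\PP^1$, the terms of $\cK\otimes\cL$ in degree $-1$ are $\cO(d_\fp-1)$ and $\cO(d_\fp-2)$, and these have no $H^1$.

We claim that $\Ext^g_A(T,A)\to E$ is surjective. The map $s\colon\mathcal V\to\cO$ factors as
\[
\mathcal V\xrightarrow{\ \iota=(2u_\tau,\,y_\tau)_\tau\ }\cO^{2g}\xrightarrow{\ (\kappa_\tau,\,x_\tau)_\tau\ }\cO .
\]
The exterior powers of $\iota$, tensored with the projection $\Kos(Q)\to\omega[r]$, give a map of complexes $\cK\to\Kos_A(\kappa,x)\otimes\omega[r]$. Taking cohomology, we obtain a morphism
\[
\lambda\colon R^\bullet\longrightarrow\Kos_A(\kappa,x)\simeq L .
\]
On the lowest terms this map of complexes is $\wedge^g\iota\otimes\mathrm{id}_\omega$. Hence, up to sign, the map $\lambda^*\colon\Ext^g_A(L,L)\to\Ext_A^g(R^\bullet,L)=E\otimes_AL$ is the composite
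\[
\wedge^g(L^{2g})^\vee\xrightarrow{\ \wedge^g\iota^\vee\ }\Gamma(P_L,\cL)\longrightarrow E\otimes_AL .
\]
The image of the first arrow contains all products $\prod_\tau\ell_\tau$ with $\ell_\tau\in\{u_\tau,y_\tau\}$, and these span $\Gamma(P_L,\cL)$. So $\lambda^*$ is surjective.

As $R^\bullet$ lies in degrees $\leq0$, the morphism $\lambda$ factors through $R/\fm R$. This space has dimension at most $2^r$ by Lemma~\ref{L:basic}(2), so it equals $T/\fm T$. Thus $\lambda$ factors through $T$, and $\Ext^g_A(T,L)\to E\otimes_AL$ is surjective. Since $T$ has projective dimension $g$, we have $\Ext^g_A(T,L)=\Ext^g_A(T,A)\otimes_AL$. The claim follows by Nakayama's lemma.

The restriction map $\Gamma(P,\cL)\to\Gamma(Z,\cL)$ factors through $E$, and $\cL$ is globally generated. So the image of $Z$ lies in the support of $E$, and by the claim it lies in the support of $T$. By Lemma~\ref{L:basic}(3), $R^\bullet\simeq R$ is Cohen--Macaulay of dimension $g$. Let $J$ be the kernel of $R\to T$. The claim and the exact sequence
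\[
\Ext^g_A(T,A)\to\Ext^g_A(R,A)\to\Ext^g_A(J,A)\to\Ext^{g+1}_A(T,A)=0
\]
give $\Ext^g_A(J,A)=0$. Hence $\dim J<g$, and $J=0$ because $R$ is Cohen--Macaulay.

Finally, $s$ vanishes modulo $\fm$. So $E\otimes_AL$ is the quotient of $\Gamma(P_L,\cL)$ by the multiples of the $Q_\fp$. The reduction of $Q_\fp$ is zero exactly when that of $\gamma_\fp$ is zero, and \eqref{E:type} follows.
\end{proof}

\subsection{Changing $I$}\label{SS:cube}
Let $\tau\notin I$ and put $I'=I\cup\{\tau\}$. Modulo $\kappa_\tau$ we have $s^I_\tau=x_\tau y_\tau$. Multiplication by $x_\tau$ in degree $-1$ and the identity in degree $0$ define a map $\Kos(x_\tau y_\tau)\to\Kos(y_\tau)$. It fits in a distinguished triangle
\begin{equation}\label{E:triangle}
\cO_{\fp(\tau)}(-1)\otimes\Kos(x_\tau)\longrightarrow\Kos(x_\tau y_\tau)\longrightarrow\Kos(y_\tau)\xrightarrow{+1}.
\end{equation}
We obtain a map $\cK_I/\kappa_\tau\to\cK_{I'}/\kappa_\tau$. The induced map $R_I/\kappa_\tau\to R_{I'}/\kappa_\tau$ is compatible with the surjections from $B$. Modulo the ideal $(\kappa)$ generated by all the $\kappa_\tau$, these maps form a commutative cube indexed by the subsets of $\Sigma$.

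\begin{lemma}\label{L:rank}
In the setting of \ref{SS:cube}, assume that $R_I^\bullet\simeq R_I$ is finite free over $\Lambda$. Then the same holds for $I'$. If $\KK$ is the fraction field of $\Lambda/\kappa_\tau$, then
\[
\rk_\Lambda R_I-\rk_\Lambda R_{I'}=\dim_\KK\,(R_I/x_\tau)\otimes_\Lambda\KK .
\]
\end{lemma}

\begin{proof}
The module $R_{I'}/(\kappa)$ is a quotient of $R_I/(\kappa)$, so $R_{I'}$ is finite over $\Lambda$. By Lemma~\ref{L:basic}(3), $R_{I'}^\bullet\simeq R_{I'}$ is zero or Cohen--Macaulay of dimension $g$. Hence it is free over $\Lambda$.

We claim that $Z_{I,\KK}$ is finite over $\Spec(A\otimes_\Lambda\KK)$. For $\sigma\neq\tau$, the element $\kappa_\sigma$ is invertible in $\KK$. So $s^I_\sigma$ is a nonzero linear form on every fibre of the corresponding factor $\PP^1$, if there is one. The only factor not covered by this is one with $\Sigma_\fp=\{\tau\}$, and there $Q_\fp$ is nonzero on every fibre by assumption. This proves the claim.

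Consequently $Z_{I,\KK}$ is the Artinian scheme $\Spec(R_I\otimes_\Lambda\KK)$, and \eqref{E:triangle} gives an exact sequence
\[
0\to\Gamma\big(Z_{I,\KK}\cap\{x_\tau=0\},\cO_{\fp(\tau)}(-1)\big)\to R_I\otimes_\Lambda\KK\to R_{I'}\otimes_\Lambda\KK\to0 .
\]
A line bundle on an Artinian scheme is trivial, and the lemma follows.
\end{proof}

\begin{prop}\label{P:total}
Assume that $R_I^\bullet\simeq R_I$ is free over $\Lambda$ for all $I$. Form the total complex of the cube $(R_I/(\kappa))_I$, with the term $I$ in degree $\#I$. Its $L$-dual is quasi-isomorphic to $\bigotimes_\fp C_\fp$, where $C_\fp=L$ if $V_\fp$ has rank one, and otherwise
\[
C_\fp=\Big[\Sym^{d_\fp-2}(V_\fp^\vee\otimes_AL)\xrightarrow{\ Q_\fp\ }\Sym^{d_\fp}(V_\fp^\vee\otimes_AL)\Big]
\]
in degrees $-1$ and $0$. Here $\Sym^{-1}=0$.
\end{prop}

\begin{proof}
By assumption $R\Gamma(P,\cK_I/(\kappa))\simeq R_I/(\kappa)$. So our complex computes the hypercohomology of the total complex of the cube $(\cK_I/(\kappa))_I$. By \eqref{E:triangle}, the latter is quasi-isomorphic to
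\[
\Kos(Q)\otimes\bigotimes_\tau\big(\cO_{\fp(\tau)}(-1)\otimes\Kos(x_\tau)\big)\simeq\big(\Kos(Q)\otimes\cL^{-1}\big)|_{P_L},
\]
since the $x_\tau$ form a regular system of parameters of $A/(\kappa)$. By Serre duality, the dual of its cohomology is $R\Gamma(P_L,\Kos(Q)\otimes\cL)=\bigotimes_\fp C_\fp$.
\end{proof}

\section{Galois Deformations and Equations for the Eigenvariety}\label{S:galois}

We fix a refinement $\alpha$ of $\pi$. In this section we attach to $(\rho,\alpha)$ a set of data as in \ref{SS:datum}, and we show that the eigenvariety satisfies the corresponding equations. The letter $A'$ denotes a finite local $L$-algebra.

\subsection{Fontaine's operators}\label{SS:fontaine}
We recall some facts on almost de Rham representations from \cite{Fon} and \cite[\S\S3.1--3.3, 3.7]{BHS}. Let $\rho'$ be a deformation of $\rho|_{\Gal_{F_\fp}}$ to $A'$, and let $\tau\in\Sigma_\fp$. The $\tau$-component $D_\tau(\rho')$ of $D_{\mathrm{pdR}}(\rho')$ is free of rank two over $A'$. It carries a nilpotent operator $\nu_\tau$, and a $\nu_\tau$-stable direct summand lifting the Hodge line. These constructions commute with base change and have the following properties.
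\begin{enumerate}
\item[(a)] The representation $\rho'$ is de Rham if and only if all the $\nu_\tau$ vanish.
\item[(b)] Each Sen weight of $\rho'$ at $\tau$ is the corresponding Sen weight of $\rho$, plus the eigenvalue of $\nu_\tau$ on the corresponding graded piece. The Hodge line corresponds to the weight $\frac{2-k_\tau-w}2$.
\item[(c)] The pair $(D_\tau,\nu_\tau)$ depends only on $\cM(\rho')=D_\rig(\rho')[1/t]$. It extends to an exact rank-preserving functor on those $(\varphi,\Gamma)$-modules over $\cR[1/t]$ which are successive extensions of modules $\cR(\unr(c))[1/t]$. If $\delta'$ deforms a crystalline character $\delta$, then $\nu_\tau$ acts on $D_\tau(\cR(\delta')[1/t])$ by $\wt_\tau(\delta')-\wt_\tau(\delta)$.
\end{enumerate}

Let $A_\rho$ be the universal ring of deformations of $\rho$ which are unramified outside $p\fN$ and have determinant $\det\rho$. Passing to the limit over its Artinian quotients, we get free $A_\rho$-modules $D_\tau$. Choose a basis of $D_\tau$ whose first vector spans the Hodge line. Since the determinant is de Rham, we can write
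\[
\nu_\tau=\begin{pmatrix}\kappa_\tau&x_\tau\\0&-\kappa_\tau\end{pmatrix}.
\]
This defines a map $A\to A_\rho$.

\begin{lemma}\label{L:selmer}
The map $A\to A_\rho$ is surjective.
\end{lemma}

\begin{proof}
A tangent vector of $A_\rho$ on which all the $\kappa_\tau$ and $x_\tau$ vanish is a de Rham deformation. The local components of $\pi$ are generic. So $H^1(F_v,\ad^0\rho)=H^1_f(F_v,\ad^0\rho)$ for $v\nmid p$, and $H^1_g=H^1_f$ above $p$ \cite[\S1]{NT}. The tangent vector therefore lies in $H^1_f(F,\ad^0\rho)$.

By \cite[Theorem~B and \S5]{NT}, this group vanishes unless $\pi$ has complex multiplication by a subfield of $F(\zeta_{p^\infty})$. The exception does not occur here. Indeed $F(\zeta_{p^\infty})/F$ is totally ramified at $\fp$, whereas a character whose twist fixes $\pi_\fp$ is unramified.
\end{proof}

\subsection{A substitute for Frobenius}
A deformation of $\rho$ has no crystalline Frobenius in general, but a non-canonical substitute will be enough. Fix $\fp$, and put $\one_c=\cR(\unr(c))[1/t]$. Let $\alpha_\fp,\beta_\fp$ be the eigenvalues of $\varphi^{d_\fp}$ on $D_{\mathrm{st}}$. Let $\mathcal A$ be the category of $(\varphi,\Gamma)$-modules over $\cR[1/t]$ which are successive extensions of $\one_{\alpha_\fp}$ and $\one_{\beta_\fp}$. It is an abelian category whose objects have finite length, and it contains every $\cM(\rho')$. The $\one_c$ are simple, pairwise non-isomorphic, and have endomorphism ring $L$. Put
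\[
\mathcal J=\cR\big(\unr(\alpha_\fp(1+\varepsilon))\big)[1/t],\qquad\varepsilon^2=0 .
\]
This self-extension of $\one_{\alpha_\fp}$ is non-split, because $\varphi^{d_\fp}$ is not semisimple on its $\Gamma$-invariants.

\begin{lemma}\label{L:functor}
There is an exact $L$-linear functor $G$ from $\mathcal A$ to $L$-vector spaces, with $\dim G(\cM)$ equal to the multiplicity of $\one_{\alpha_\fp}$ in $\cM$, together with
\begin{enumerate}
\item injective natural transformations $h_\tau\colon G\to D_\tau$ for $\tau\in\Sigma_\fp$;
\item a natural endomorphism $\gamma$ of $G$ which is zero on $G(\one_{\alpha_\fp})$ and nonzero on $G(\mathcal J)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal P=(\mathcal P_i)$ be a projective cover of $\one_{\alpha_\fp}$ in the category of pro-objects of $\mathcal A$ \cite{Gab}, and put $G=\Hom(\mathcal P,-)$. Natural transformations $G\to D_\tau$ correspond to elements of $\varprojlim D_\tau(\mathcal P_i)$, and this space surjects onto $D_\tau(\one_{\alpha_\fp})$. Choose $h_\tau$ with nonzero image there. It is injective on simple objects, hence on all objects by induction on the length.

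The composite $\mathcal P\to\one_{\alpha_\fp}\subset\mathcal J$ lifts, along a surjection $\mathcal P\to\mathcal J$, to an endomorphism of $\mathcal P$. This endomorphism induces the required $\gamma$.
\end{proof}

\subsection{The data attached to $(\rho,\alpha)$}\label{SS:galoisdatum}
Let $\cM\in\mathcal A$ carry a flat action of $A'$. By exactness, $G(\cM)$ is free over $A'$, and its formation commutes with base change. By naturality, $h_\tau$ and $\gamma$ are $A'$-linear and also commute with base change.

Applying this to the universal deformation, we obtain a free $A_\rho$-module with an endomorphism and split injections $h_\tau$ into the $D_\tau$. Let $(u_\tau,y_\tau)$ be the two coordinates of $h_\tau$ in the basis chosen in \ref{SS:fontaine}. We lift all of this arbitrarily to $A$, and get $V_\fp$, $\gamma_\fp$, $u_\tau$ and $y_\tau$.

\begin{lemma}\label{L:closedfibre}
\begin{enumerate}
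\item $V_\fp$ has rank two if and only if $\alpha_\fp=\beta_\fp$. In that case, $\gamma_\fp\equiv0\pmod\fm$ if and only if $\fp$ is scalar. A scalar prime has $d_\fp\geq2$. In particular the assumptions of \ref{SS:datum} hold.
\item $Z_I$ is nonempty if and only if $\alpha$ is $I$-critical.
\end{enumerate}
\end{lemma}

\begin{proof}
The assertion on the rank is clear. If $\alpha_\fp=\beta_\fp$, then $\rho$ is crystalline at $\fp$, and $\cM(\rho)=D_\cris\otimes\cR[1/t]$. This is $\one_{\alpha_\fp}^{\oplus2}$ if $\fp$ is scalar, and $\mathcal J$ if not. If $\fp$ were scalar with $d_\fp=1$, the Hodge line would be $\varphi$-stable. This contradicts weak admissibility, as $\frac{w+k_\tau-2}2>\frac{w-1}2$. This proves (1).

The scheme $Z_I$ is proper over $A$, so it is nonempty if and only if its closed fibre is. A point of the closed fibre is a collection of $\gamma$-stable lines in the spaces $G(\cM(\rho))$, which $h_\tau$ maps to the Hodge line for $\tau\in I$. In each case, the $\gamma$-stable lines are those coming from subobjects of $\cM(\rho)$ isomorphic to $\one_{\alpha_\fp}$. Such subobjects correspond to the $\varphi$-stable rank one submodules of $D_\cris$ with $\varphi^{d_\fp}=\alpha_\fp$. This proves (2).
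\end{proof}

\subsection{The Hecke algebras}
Let $\xi\colon\mathscr H\to L$ be the eigensystem of $(\pi,\alpha)$. If $\xi$ occurs in $S^\dagger_{k^I}$, let $\TT_I$ be the completed local ring of $\cE$ at the corresponding point. Otherwise put $\TT_I=0$.

When $\TT_I\neq0$, Proposition~\ref{P:family}(2) gives a map $A\to A_\rho\to\TT_I$. We extend it to $A[a_\fp:\fp\mid p]$ by sending $a_\fp$ to the scalar by which $\gamma$ acts on $G(\cR(\delta_\fp)[1/t])$. This scalar is defined as a limit over the Artinian quotients of $\TT_I$.

\begin{prop}\label{P:surjection}
\begin{enumerate}
\item The map above factors through $B$ and induces a surjection $R_I\to\TT_I$.
\item $\TT_I$ is finite free over $\Lambda$, and the dual of the generalized eigenspace $(S^\dagger_{k^I})_\xi$ is free of rank one over $\TT_I/(\kappa)$.
\item The maps $\Theta_\tau$ between these generalized eigenspaces are $B$-linear.
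\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $\TT_I\neq0$. Let $\eta_\tau\in\TT_I$ be the difference between $\wt_\tau(\delta_{\fp(\tau)})$ and its value at the closed point. Comparing Proposition~\ref{P:family}(2) with \ref{SS:fontaine}(b) gives
\begin{equation}\label{E:eta}
\eta_\tau=-\kappa_\tau\quad(\tau\notin I),\qquad\eta_\tau=\kappa_\tau\quad(\tau\in I).
\end{equation}
So $\Lambda$ is the completed local ring of the weight space, and (2) follows from Proposition~\ref{P:family}(1).

Let $U'$ be as in Proposition~\ref{P:family}(4). Let $\widehat\cO$ be its completed local ring at a point above the closed point of $\TT_I$. Invert $t$ in the map $\cR(\delta_\fp)\to D_\rig$ and apply $G$. This gives a vector $v_\fp\in V_\fp\otimes_A\widehat\cO$. It is nonzero modulo the maximal ideal, because a nonzero map out of $\one_{\alpha_\fp}$ is injective. By naturality and \ref{SS:fontaine}(c), we have
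\[
\gamma_\fp v_\fp=a_\fp v_\fp,\qquad\kappa_\tau u_\tau+x_\tau y_\tau=\eta_\tau u_\tau,\qquad-\kappa_\tau y_\tau=\eta_\tau y_\tau ,
\]
where $u_\tau$ and $y_\tau$ are evaluated at $v_{\fp(\tau)}$. Now use \eqref{E:eta}. For $\tau\notin I$, the second equation says that $s^I_\tau=0$. For $\tau\in I$, the third says that $\kappa_\tau y_\tau=0$. As $\kappa_\tau$ is not a zero divisor in $\widehat\cO$, we get $s^I_\tau=0$ in this case too.

Thus $(v_\fp)$ is a point of $Z_I(\widehat\cO)$, and $A[a_\fp:\fp\mid p]\to\widehat\cO$ factors through $\Gamma(Z_I,\cO)$. Since $U$ is reduced, the theorem on formal functions shows that $\TT_I$ embeds in the product of the rings $\widehat\cO$. By Lemma~\ref{L:basic}(2), our map therefore factors through $B$ and through $R_I$.

For surjectivity, consider a map $\TT_I\to L[\varepsilon]$ which kills the maximal ideal of $B$. The $T_v$ and the weight are constant on it. If some $U_\fp$ were not constant, then by \eqref{E:delta} the module $\cR(\delta_\fp)[1/t]$ over $L[\varepsilon]$ would be isomorphic to $\mathcal J$. The image of $a_\fp$ would then be nonzero. So the tangent vector is zero by Proposition~\ref{P:family}(3). This proves (1).

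Finally, the action of $A$ on $(S^\dagger_{k^I})_\xi$ is determined by that of the $T_v$. The action of $a_\fp$ is determined by that of $U_\fp$, since in fixed weight $\cR(\delta_\fp)[1/t]\simeq\cR(\unr(U_\fp))[1/t]$. Both recipes are independent of $I$, which proves (3).
\end{proof}

\section{Local Structure of the Eigenvariety}\label{S:RT}

We now show that the equations of the previous section cut out the eigenvariety exactly. We need one more standard fact.

\begin{lemma}\label{L:dR}
Let $\rho_Y$ be a family of two-dimensional representations of $\Gal_{F_\fp}$ over a reduced affinoid $Y$. Assume that its Sen weights at $\tau$ are two fixed integers, and that it is de Rham at a Zariski dense set of points. Then $\nu_\tau$ vanishes over every Artinian local quotient of $\cO(Y)$.
\end{lemma}

\begin{proof}
This is the argument of \cite[\S5.3]{BC} for one embedding; see also \cite[Appendix~A]{Wu}. For $n$ and $b$ large, consider the $\tau$-component of $t^{-b}D^{+}_{\mathrm{dif},n}(\rho_Y)/t^{b}D^{+}_{\mathrm{dif},n}(\rho_Y)$. It is a finite projective $\cO(Y)$-module whose formation commutes with base change. The infinitesimal action $\nabla$ of $\Gamma$ has constant characteristic polynomial, so its generalized kernel is a direct summand. Over an Artinian quotient, this summand with the operator $\nabla$ is a scalar extension of $(D_\tau,\pm\nu_\tau)$. So $\nabla$ vanishes on the summand at a dense set of points, and hence identically.
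\end{proof}

\begin{theorem}\label{T:RT}
For every $I\subseteq\Sigma$, the map $R_I^\bullet\to\TT_I$ is a quasi-isomorphism.
\end{theorem}

\begin{proof}
We start with $I=\emptyset$. The ring $\TT_\emptyset$ is nonzero and finite free over $\Lambda$, so it is Cohen--Macaulay of dimension $g$. The generalized $\xi$-eigenspace in the classical forms of Iwahori level has dimension $2^r$, by Lemma~\ref{L:closedfibre}(1). The $T_v$ act on it by scalars, so it is killed by $\fm$. By Proposition~\ref{P:surjection}(2), its dual is a quotient of $\TT_\emptyset/\fm\TT_\emptyset$. Thus Proposition~\ref{P:criterion} applies.

Now assume the theorem for $I$. Let $\tau\in\Sigma_\fp$ lie outside $I$, and put $I'=I\cup\{\tau\}$. By Lemma~\ref{L:rank} and Proposition~\ref{P:surjection}, the map $R^\bullet_{I'}\simeq R_{I'}\to\TT_{I'}$ is a surjection of finite free $\Lambda$-modules. By the rank formula of that lemma, it suffices to prove that
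\begin{equation}\label{E:goal}
\rk_\Lambda\TT_I-\rk_\Lambda\TT_{I'}\leq\dim_\KK\,(\TT_I/x_\tau)\otimes_\Lambda\KK .
\end{equation}
If $Z_{I'}$ is empty, then $R_{I'}=\TT_{I'}=0$ and there is nothing to prove. So assume that $\alpha$ is $I'$-critical. Then it is $I$-critical, and $\TT_I\neq0$. Let $U\to W$ be the neighbourhood given by Proposition~\ref{P:family} in weight $k^I$. If $d_\fp=1$, weak admissibility gives $\val_p(\alpha_\fp)\geq\frac{w+k_\tau-2}2$, that is, $\val_p(U^0_\fp)\geq k_\tau-1$. Hence Lemma~\ref{L:coleman} applies to $U$ and $\tau$.

Let $H\subset W$ be the hypersurface through $k^I$ on which $\wt_\tau$ is constant. Multiplication by $\tau^{1-k_\tau}$ identifies it with the similar hypersurface through $k^{I'}$. Let $h$ be the slope on $U$. After shrinking, we have two finite projective $\cO(H)$-modules: the module $M$ of forms of slope $\leq h$ near $k^I$, and the module $M'$ of forms of slope $\leq h-k_\tau+1$ near $k^{I'}$. We multiply the action of $U^0_\fp$ on $M'$ by $p^{k_\tau-1}$. Then, at each integral weight $m'\in H$ with all entries $\geq2$, the operator $\Theta_\tau$ is a Hecke equivariant injection $M'_{m'}\to M_{m'}$.

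Shrinking $H$ again, we find an idempotent in the Hecke algebra of $M\oplus M'$ which, at the centre of $H$, cuts out the generalized $\xi$-eigenspaces. Its images in $M$ and $M'$ have ranks $\rk_\Lambda\TT_I$ and $\rk_\Lambda\TT_{I'}$. Its image in $M$ is the part supported on $U$. It commutes with $\Theta_\tau$ at every $m'$ as above. So if $m'_\sigma$ is large for all $\sigma\neq\tau$, Lemma~\ref{L:coleman} gives
\begin{equation}\label{E:count}
\rk_\Lambda\TT_I-\rk_\Lambda\TT_{I'}\leq\#\{\xi'\in U(\overline\Q_p)\text{ above }m':\rho_{\xi'}\text{ is de Rham}\}.
\end{equation}

Let $Y$ be the Zariski closure of the set of de Rham points of $U\times_WH$, with its reduced structure. The weights $m'$ allowed in \eqref{E:count} are Zariski dense in $H$. We can therefore choose one for which the right hand side is at most the generic rank of $\cO(Y)$ over $\cO(H)$. By Lemma~\ref{L:dR}, the completion of $\cO(Y)$ at the centre of $H$ is a quotient of $\TT_I/(\kappa_\tau,x_\tau)$. So this generic rank is at most the right hand side of \eqref{E:goal}. This proves \eqref{E:goal}, and the theorem follows by induction.
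\end{proof}

\begin{theorem}\label{T:gorenstein}
The ring $\TT_\emptyset$ is regular if $\alpha_\fp\neq\beta_\fp$ for all $\fp$. It is a complete intersection if no $\fp$ is scalar. It is not Gorenstein if some $\fp$ is scalar.
\end{theorem}

\begin{proof}
In the first case $P=\Spec A$. The $g$ equations $s^\emptyset_\tau$ have independent linear terms, because one of $u_\tau,y_\tau$ is a unit.

If no $\fp$ is scalar, the closed fibre of $Z_\emptyset$ is supported at one point. So $Z_\emptyset$ is finite over $A$ and equals $\Spec\TT_\emptyset$. It has dimension $g$, and it is cut out by $g+r$ equations in a regular local scheme of dimension $2g+r$.

If $\TT_\emptyset$ is Gorenstein, then $\Ext^g_A(\TT_\emptyset,A)\simeq\TT_\emptyset$, which is generated over $A$ by $2^r$ elements. If some $\fp$ is scalar, this contradicts \eqref{E:type}, since $d_\fp+1\geq3$.
\end{proof}

\begin{theorem}\label{T:companion}
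The following are equivalent:
\begin{enumerate}
\item $\alpha$ is $I$-critical;
\item the eigensystem $\xi$ occurs in $S^\dagger_{k^I}$;
\item the eigenform attached to $(\pi,\alpha)$ lies in the image of $\prod_{\tau\in I}\Theta_\tau$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemmas~\ref{L:closedfibre}(2) and \ref{L:basic}(3), condition (1) says that $R_I\neq0$. Condition (2) says that $\TT_I\neq0$. So they are equivalent by Theorem~\ref{T:RT}. The equivalence of (2) and (3) follows from \ref{SS:theta}(d).
\end{proof}

\section{Computation of the Rigid Cohomology}\label{S:cohomology}

It remains to combine Theorem~\ref{T:RT} with Proposition~\ref{P:total}.

\begin{theorem}\label{T:cohomology}
Let $\xi$ be the eigensystem of a refinement $\alpha$ of $\pi$. There is a quasi-isomorphism
\[
(\sC_k^\bullet)_\xi\simeq\Big(\bigotimes_\fp C_\fp\Big)[-g].
\]
The complex $C_\fp$ has cohomology only in degrees $0$ and $-1$, and
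\[
\big(\dim H^0(C_\fp),\dim H^{-1}(C_\fp)\big)=
\begin{cases}
(1,0)&\text{if }\alpha_\fp\neq\beta_\fp,\\
(2,0)&\text{if $\alpha_\fp=\beta_\fp$ and $\fp$ is not scalar},\\
(d_\fp+1,d_\fp-1)&\text{if $\fp$ is scalar}.
\end{cases}
\]
Consequently $\sum_i\mu_i(\pi)t^i=\prod_\fp P_\fp(t)$.
\end{theorem}

\begin{proof}
Choose a generator of the dual of $(S^\dagger_k)_\xi$ over $B$. The operators $\Theta_\tau$ are injective and $B$-linear, and they commute. So this generator restricts to a compatible system of generators of the duals of all the $(S^\dagger_{k^I})_\xi$. By Proposition~\ref{P:surjection} and Theorem~\ref{T:RT}, these duals then form the cube of quotients $R_I/(\kappa)$ of $B$. The first assertion is now Proposition~\ref{P:total}.

By Lemma~\ref{L:closedfibre}(1), when $\alpha_\fp=\beta_\fp$ the differential of $C_\fp$ is zero if $\fp$ is scalar. Otherwise it is multiplication by a nonzero quadratic form, hence injective. This gives the dimensions.

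The irreducible subquotients of $H^i_\rig$ come from automorphic representations \cite[Theorem~6.1(1)]{TX}. By strong multiplicity one and the theory of newforms, $\mu_i(\pi)$ is therefore the dimension of the generalized eigenspace of the $T_v$ and $S_v$ attached to $\pi$, at level $K_1(\fN)$. By \ref{SS:theta}(a), only eigensystems of finite slope contribute to it. By Proposition~\ref{P:family}, each of these is the eigensystem of a refinement of $\pi$. There are two choices for $\alpha_\fp$ if $\pi_\fp$ is unramified with distinct parameters, and one choice otherwise. Summing over the refinements gives the last assertion.
\end{proof}

\begin{cor}\label{C:euler}
Let $K^p$ be any tame level.
\begin{enumerate}
\item In the Grothendieck group of modules over the tame Hecke algebra and the operators $U_\fp$, the cuspidal part of $\sum_i(-1)^{g-i}[H^i_\rig]$ equals the class of the space $S_{(k,w)}(K^p\Iw_p)$ of classical cusp forms.
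\item Assume that $k$ is not parallel. Then
\[
\dim\Big(S^\dagger_k\Big/\sum_\tau\Theta_\tau S^\dagger_{k^{\{\tau\}}}\Big)\geq\dim S_{(k,w)}(K^p\Iw_p).
\]
Equality holds if and only if $\sC^\bullet_k$ is exact in degrees $<g$, and if and only if no representation occurring in $S_{(k,w)}(K^p\Iw_p)$ has a scalar prime.
\end{enumerate}
\end{cor}

\begin{proof}
The Euler characteristic of $C_\fp$ is the multiplicity of $\alpha_\fp$ as an eigenvalue of $U_\fp$ on $\pi_\fp^{\Iw_\fp}$. This gives (1). When $k$ is not parallel, only cuspidal representations contribute to the cohomology of the Goren--Oort strata, and hence to $H^\star_\rig$; see the proofs of \cite[Theorems~5.12 and 6.1]{TX}. So (2) follows from Theorem~\ref{T:cohomology}.
\end{proof}

\begin{example}
Let $f$ be an elliptic newform of weight at least $2$ and level prime to $p$, with $a_p(f)=0$. Its crystalline Frobenius has distinct eigenvalues of opposite sign, so the square of that Frobenius is a scalar. Let $F$ be a totally real cyclic field of even degree $g$ in which $p$ is inert, and let $\pi$ be the base change of $f$. Then $p$ is scalar, and
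\[
\mu_g(\pi)=g+1,\qquad\mu_{g-1}(\pi)=g-1 .
\]
The eigenvariety is not Gorenstein at the unique refinement of $\pi$.

Since $\varphi^g$ is a scalar, the Hodge line at any one $\tau$ extends to a $\varphi$-stable rank one submodule. So the $p$-stabilized eigenform lies in the image of $\Theta_\tau$ for every $\tau$, whether or not $f$ has complex multiplication. Over $\Q$, by contrast, Coleman's question \cite{Col} is expected to have the answer that a classical cuspidal eigenform in the image of $\theta^{k-1}$ has complex multiplication. A concrete instance is the weight two newform of level $11$, with $p=19$ and $F=\Q(\sqrt2)$.
\end{example}

\begin{remark}
Suppose that $g=2$, that $p$ is inert and that $\pi_p$ is unramified. By \cite[Proposition~4.10]{TX}, the $\pi$-part of $H^1_\rig$ is the kernel of the Gysin map from the two families of Goren--Oort curves. So, in every weight, the two resulting Tate classes in rigid cohomology are linearly dependent if and only if $p$ is scalar. In weight two, dependence for equal Satake parameters was observed in \cite{TX2} as a consequence of the Hodge index theorem. No such positivity statement is available with nontrivial coefficients.
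\end{remark}

\end{document}
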